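# Non-uniqueness of smooth solutions of the BGK equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Cauchy problem for the BGK model of the Boltzmann equation is not uniquely solvable, on the torus or in the whole space, in any dimension $d\ge2$. There are Schwartz initial data, vanishing over a single point of space, with a continuum of global solutions that are smooth up to $t=0$ and rapidly decreasing. In the whole space such data are dense among nonnegative Schwartz functions. In particular, Perthame's solutions are not unique, and the density lower bound in the Perthame–Pulvirenti uniqueness theorem cannot be dropped.

## 1. Introduction

Let $\Omega=\mathbb R^d$ or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. The BGK equation [1] is

$$\partial_tf+v\cdot\nabla_xf=M[f]-f,\qquad M[f]=\frac{\rho}{(2\pi T)^{d/2}}e^{-|v-u|^2/2T},\tag{1}$$

where $U=(\rho,\rho u,\rho|u|^2+d\rho T)=\int(1,v,|v|^2)f\,dv$, and $M[f]=0$ where $\rho=0$. Its mild form is

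$$f(t,x,v)=e^{-t}f_0(x-tv,v)+\int_0^te^{-\tau}M[f](t-\tau,x-\tau v,v)\,d\tau.\tag{2}$$

### Previous results

Perthame [2] constructed global solutions for data of finite mass, second moments and entropy. Their uniqueness has remained open. Perthame and Pulvirenti [3] proved uniqueness on the torus for data in a polynomially weighted $L^\infty$ space satisfying $\int f_0(x-tv,v)\,dv\ge c>0$. Mischler [4] extended this theory to the whole space.

Lee, Park and Yun [5] showed that exponential velocity weights can be lost instantly. Lee, Park, Son and Yun [6] showed the same for inflow into vacuum. The solutions in both papers are unique in the classes where they are constructed. Park and Yun [7] proved uniqueness for small data without a density lower bound, when the collision frequency is a suitable power $\rho^\alpha T^\beta$ with $\alpha>1/3$. We know of no previous example of non-uniqueness for (1).

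For the hard-sphere Boltzmann equation, non-uniqueness of renormalized solutions was recently obtained in the preprints [8]. The data there are unbounded. For that equation uniqueness holds among solutions bounded by a Maxwellian [9].

### Results

Let $\mathcal S$ be the Schwartz space on $\Omega\times\mathbb R^d$. A *Schwartz solution* is a nonnegative $f\in C^\infty([0,\infty);\mathcal S)$ satisfying (1) at every point.

**Theorem 1.** *Let $d\ge2$, and let $0\le g\in\mathcal S$ vanish for $x$ near $0$; the case $g=0$ is allowed. Every neighbourhood of $g$ in $\mathcal S$ contains a datum $f_0$ with the following properties.*

1. *$g\le f_0\le g+e^{-|v|^2}$, and $f_0(x,v)>0$ whenever $x\neq0$.*
2. *Equation (1) has a continuum of distinct Schwartz solutions with datum $f_0$, all positive for $t>0$.*
3. *Two of these solutions differ on every interval $[0,\tau]$, $\tau>0$.*

**Theorem 2.** *Let $d\ge2$. There is $0\le f_0\in C_c^\infty(\Omega\times\mathbb R^d)$ with a continuum of global mild solutions. Each is bounded and rapidly decreasing in $(x,v)$, locally uniformly in time.*

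**Density.** By truncation and translation, data with a continuum of Schwartz solutions are dense in the nonnegative cone of $\mathcal S$ when $\Omega=\mathbb R^d$. When $\Omega=\mathbb T^d$ they are dense in the nonnegative cone of $L^1(\langle v\rangle^2dx\,dv)$.

**Admissibility.** The solutions in Theorem 1 satisfy all local conservation laws, and the H-theorem with equality. These conditions therefore do not select a solution.

**Sharpness.** On the torus, a Schwartz datum whose density is everywhere positive has at most one Schwartz solution (see Section 8). Theorem 1 shows that a single vacuum point can destroy uniqueness. We do not treat $d=1$.

### The idea

The starting point is the mechanism of [5, 6]. The width of $M[f]$ is a ratio of moments. Near vacuum, a very rarefied population of fast particles can therefore make the gas emit particles at velocities that were essentially absent. As in those papers, we control this effect by comparison with damped free transport. Here we iterate it infinitely often.

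Cold packets $k$ and $k+1$ narrowly miss each other at time $4^{-k}$. If packet $k+1$ has been heated, it emits a halo that crosses the gap. The halo is fast relative to the much heavier packet $k$ and heats it. Thus the chain can stay cold, or it can carry a signal coming from $k=\infty$.

Encounters accumulating at $t=0$ were used for sticky particles by Bressan and Nguyen [10]. Cold components at geometric scales, and the comparison of unseeded with vanishingly seeded approximations, also appear in [8]. The growth there comes from unbounded collision frequencies, whereas ours equals one. The integration by parts in Section 7 is in the spirit of the mixture lemma of Liu and Yu [11].

## 2. Solutions without vacuum

We identify functions on the torus with periodic functions. Put $\|F\|_q=\sup_{x,v}\langle v\rangle^q|F|$. Let $\mathcal X$ consist of the smooth functions on $\mathbb R^d\times\mathbb R^d$ all of whose derivatives have all these norms finite. We use the inequality of [3]:

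$$\sup_v\langle v\rangle^qM[F]\le C_q\sup_v\langle v\rangle^qF\qquad(F\ge0;\ q=0\text{ or }q>d+2).\tag{3}$$

The next lemma is the standard theory of [3].

**Lemma 1.** *Let $F_0\in\mathcal X$ and $F_0\ge\eta e^{-|v|^2}$ with $\eta>0$. Then (1) has a unique nonnegative solution $F\in C^\infty([0,\infty);\mathcal X)$. For $q>d+2$ it satisfies $\|F(t)\|_q\le e^{C_qt}\|F_0\|_q$. For fixed $\eta$ it depends continuously on $F_0$ in this norm, locally uniformly in time.*

*Proof.* By (3), the Picard iterates of (2) satisfy the stated upper bound, and also $F\ge\eta e^{-t-|v|^2}$. On a bounded time interval their moments $U$ therefore lie in a compact convex subset of the open convex cone $\{\rho>0,\ T>0\}$. On this cone the map $U\mapsto M\in\mathcal S(\mathbb R^d_v)$ is smooth. Hence $F\mapsto M[F]$ is Lipschitz in $\|\cdot\|_q$, which gives convergence, uniqueness and continuous dependence.

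The derivative $\partial_x^\alpha M$ is linear in the highest derivatives of $U$. Induction and Gronwall's lemma thus bound all $x$-derivatives of the iterates. The $v$- and $t$-derivatives are then bounded using (2) and (1). ∎

Fix $g$ as in Theorem 1. Choose nondecreasing constants $A_q\ge1$ such that:

- every solution from Lemma 1 with $F_0\le g+e^{-|v|^2}$ satisfies $\|F(t)\|_q\le A_q$ for $t\le q$;
- $\langle v\rangle^qe^{-|v|^2}\le A_q$;
- $\langle x\rangle^q\langle v\rangle^q|\partial_x^\alpha g|\le A_q$ for $|\alpha|\le q$, where $|x|$ is the distance to $0$ in $\Omega$.

## 3. The data

We choose three large parameters in order: $\Gamma$ depending on $d$, then $p\ge40$ with $4^p\ge\Gamma$, then $k_0$ depending on $g,\Gamma,p$.

In Sections 3–6, the constants $c$, $C$ and those implied by $\asymp$ depend only on $d$ unless indicated. The notation $o(\cdot)$ refers to $k\to\infty$ with $g,\Gamma,p$ fixed, uniformly in all other parameters.

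### Scales

Choose nondecreasing integers $N_k\to\infty$ with $N_1=2$ and $N_{2k}\le N_k+1$. Let them grow so slowly that $A_{q_k}\le2^k$ for large $k$, where $q_k=N_k^3$. Set

$$t_k=4^{-k},\quad\varepsilon_k=4^{-N_k},\quad w_k=\varepsilon_1\cdots\varepsilon_k,\quad k'=k-\lceil k/N_k\rceil,\quad V_k=t_{k'}/t_k.$$

Then $\varepsilon_k\to0$, $\varepsilon_{k+1}\asymp\varepsilon_k$ and $\varepsilon_k\ge ck^{-2}$. In particular $t_k/\varepsilon_k\to0$. The sequence $k'$ is nondecreasing, and $k/2\le k'\le k-3$ for large $k$.

For every fixed $C$ and all large $k$,

$$w_k\le t_k^C,\qquad w_{k'-1}\le t_k^{-2}w_k,\qquad A_{q_k}(C/V_k)^{q_k-C}\le w_k^4.\tag{4}$$

The second bound follows from $w_k/w_{k'-1}\ge\varepsilon_k^{k/N_k+2}=t_k\varepsilon_k^2$. The third follows from $V_k\ge4^{k/N_k}$ and $w_k\ge4^{-kN_k}$.

The size, mass, critical thermal speed and critical energy of packet $k$ are

$$\ell_k=\varepsilon_kt_k^2,\qquad m_k=\Gamma^kw_k,\qquad\delta_k=\ell_k/t_k,\qquad b_k=m_k\ell_k\delta_k^2.$$

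With $\mu_k=m_{k+1}\ell_k$ we have

$$\mu_k\asymp\Gamma m_k\delta_k^2,\qquad b_{k+1}\asymp\Gamma\varepsilon_kb_k,\qquad t_k^2b_{k+1}\asymp\mu_k\ell_k^2.\tag{5}$$

The time intervals $J_k=(t_k/2,2t_k]$ are consecutive and accumulate at $0$.

### Geometry

Identify a coordinate plane of $\mathbb R^d$ with $\mathbb C$. Put $\zeta=e^{2\pi\mathrm i/3}$ and $z_0=(-10+2\sqrt3\,\mathrm i)/7$. Define

$$\xi_k=\zeta^k,\qquad x_k(t)=\zeta^k(t+z_0t_k)+\ell_k\zeta^{k+2},\qquad h_k(t)=\ell_k+|t-t_k|.$$

Let $B_k(t)$ be the closed ball of radius $\ell_k/4$ about $x_k(t)$. Distinct velocities $\xi_k$ are at distance $\sqrt3$.

**Lemma 2.** *For large $i<j$ and $t\ge0$:*

*(a) If $x\in B_i(t)$ and $y\in B_{i+1}(t)$, then $|x-y|\asymp h_i(t)$.*

*(b) If $j\ge i+2$ and $\xi_i\ne\xi_j$, then $\operatorname{dist}(B_i(t),B_j(t))\ge c(t+t_i)$.*

*(c) If $\xi_i=\xi_j$ or $t=0$, then $\operatorname{dist}(B_i(t),B_j(t))\ge t_i$. Also $B_i(0)\subset\{|x|\le2t_i\}$.*

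*Proof.* Since $1+z_0=\zeta(1+z_0/4)$,

$$x_i(t)-x_{i+1}(t)=(t-t_i)(\xi_i-\xi_{i+1})+\ell_i\xi_{i+2}-\ell_{i+1}\xi_{i+3}.$$

Its component along $\xi_{i+2}$ is $\ell_i+\ell_{i+1}/2$. This gives (a).

For (b), put $l=j-i$. Up to $O(\ell_i)$, the vector $\zeta^{-i}(x_i-x_j)$ equals $t(1-\zeta^l)+z_0t_i(1-4^{-l}\zeta^l)$. The latter has modulus at least $\sqrt3\,t-2t_i$. Its component along $\zeta^{-l}$ is

$$t_i\big(\operatorname{Re}(z_0\zeta^l)-4^{-l}\operatorname{Re}(z_0\zeta^{2l})\big)\ge t_i/4,$$

because $\operatorname{Re}(z_0\zeta)=2/7$ and $\operatorname{Re}(z_0\zeta^2)=8/7$. Part (c) follows from $3/2<|z_0|<8/5$. ∎

### Packets, seed and background

Fix $\chi\in C_c^\infty(\{|x|<1/5\})$ with $0\le\chi\le1$ and $\chi=1$ on $\{|x|\le1/8\}$. The packets and the seed are

$$g_k=m_k\ell_k^{-d}t_k^{-pd}\,\chi\Big(\frac{x-x_k(0)}{\ell_k}\Big)\chi\Big(\frac{v-\xi_k}{t_k^p}\Big),$$

$$\tilde g_n=\frac{m_{n-1}\delta_{n-1}^{2-d}}{\ell_n^d\int\chi}\,\chi\Big(\frac{x-x_n(0)}{\ell_n}\Big)\chi\Big(\frac{v-\xi_n}{C_0\delta_n}\Big).$$

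By Lemma 2(a), we can fix the absolute constant $C_0$ so that

$$\int\tilde g_n(x-tv,v)\,dv=(t_{n-1}/t)^d\,m_{n-1}\ell_{n-1}^{-d}\delta_{n-1}^2\tag{6}$$

whenever $|t-t_{n-1}|\le\ell_{n-1}$ and $x\in B_{n-1}(t)$. By (5), the seed has mass at most $Cm_n\ell_n$, and $\iint|v-\xi_n|^2\tilde g_n\le Cb_n$.

On $\Omega$ put $r(t,x)=\min\{1,\ t+|x|,\ 1/|x|\}$. Let $w(r)=w_k$ for $t_{k+1}<r\le t_k$, with $w_0=1$ and $w(0)=0$. Choose $\beta\in C^\infty(\Omega)$ such that, with $r=r(0,x)$,

$$c_pr^{p+1}w(r)\le\beta(x)\le r^pw(r),\qquad|\partial^\alpha\beta(x)|\le C_\alpha r^{-|\alpha|}w(r).$$

For example, take $\sum_kt_{k+2}^pw_{k+2}\psi_k$, where $(\psi_k)$ is a standard partition of unity subordinate to the shells $\{t_{k+2}<r<t_{k-1}\}$.

For $\vartheta\in[0,1/4]$, $n\ge k_0+2$ and $a\in[0,1]$, define

$$f_0=g+\vartheta\beta e^{-|v|^2}+\sum_{k\ge k_0}g_k,$$

$$F_0^{n,a}=g+(\vartheta\beta+w_n^2)e^{-|v|^2}+\sum_{k=k_0}^ng_k+a\tilde g_n.$$

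On the torus the packets and the seed are periodized.

Each derivative of $g_k$ or $\tilde g_k$ is bounded by $w_k$ times a fixed negative power of $t_k$. By (4), $f_0\in\mathcal S$, and $f_0\to g$ in $\mathcal S$ as $\vartheta\to0$ and $k_0\to\infty$. Likewise $F_0^{n,a}\to f_0$ in $\mathcal X$ as $n\to\infty$, uniformly in $a$. For large $k_0$ all these data are at most $g+e^{-|v|^2}$.

Let $F=F^{n,a}$ be the solution given by Lemma 1. We will distinguish solutions by the linear functionals

$$\Phi_k(F)=\frac1{b_k}\int_{J_k}\int_{B_k(t)}\mathcal E_k\,dx\,dt,\qquad\mathcal E_k=\int|v-\xi_k|^2F\,dv.$$

**Proposition 3.** *For $k_0\le k<n$, we have $\Phi_k(F^{n,0})\le t_k$ and $\Phi_k(F^{n,1})\ge c\Gamma^{-1/2}$.*

Sections 4–6 prove this proposition. We work there on $\mathbb R^d$. In the periodic case, "packet" means the copy near the origin.

## 4. Tagged particles

Put $G=M[F]/\rho$. Then $F$ solves the linear equation

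$$\partial_t\varphi+v\cdot\nabla_x\varphi+\varphi=G\int\varphi\,dv.\tag{7}$$

Its Duhamel series describes particles that fly freely and, at the times of an independent rate-one Poisson clock, jump to a new velocity drawn from $G(t,x,\cdot)$. If $0\le\varphi(0)\le F(0)$, then $0\le\varphi\le F$.

Let $F_j$ solve (7) with datum $g_j$ for $k_0\le j<n$, and with datum $g_n+a\tilde g_n$ for $j=n$. Set $F_j=0$ for other $j$. We say that the particles of $F_j$ have *label* $j$. Their total mass is at most $m_j$. Define

$$\rho_j=\int F_j\,dv,\qquad e_j=\int|v-\xi_j|^2F_j\,dv,\qquad E_j(t)=\int e_j\,dx,$$

$$S_j(t)=\iint|v-\xi_j|^2\rho_jG\,dv\,dx=\int\frac{\rho_j}{\rho}\,\mathcal E_j\,dx.$$

By (7),

$$E_j(t)\le E_j(0)+\int_0^tS_j.\tag{8}$$

The packet $g_j$ contributes at most $m_jt_j^{2p}\le t_j^pw_j$ to $E_j(0)$.

For a set of labels $\Lambda$, put $R=F-\sum_{l\in\Lambda}F_l$. Then, pointwise,

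$$\mathcal E_j\le2\sum_{l\in\Lambda}e_l+6\sum_{l\in\Lambda,\ \xi_l\ne\xi_j}\rho_l+2\int\langle v\rangle^2R\,dv.\tag{9}$$

The next lemma controls the last term.

**Lemma 4.** *Let $t\le2t_k$ and $k_0/2\le i\le\min\{k',n\}$. Let $\Lambda=\{i\}$ or $\Lambda=\{j:j\ge i\}$. Let $\mathcal U$ be the $t_i/2$-neighbourhood of $K=\bigcup_{j\in\Lambda}B_j(0)$. Then, at time $t$,*

$$\int_{\mathcal U}\int\langle v\rangle^2R+\sum_{j\in\Lambda}\int_{\mathcal U^c}\frac{\rho_j}\rho\int\langle v\rangle^2R\le t_i^{p-3}w_i.$$

*Proof.* Let $0\le\varphi\le F$ solve (7). Let $D$ be 1-Lipschitz, with $0\le D\le1+|x|$, and let it vanish on the spatial support of $\varphi(0)$. Put $q=q_k-d-1$ and $y=\iint\langle x\rangle^{-d-1}D^q\varphi$.

The continuity equation and Hölder's inequality give

$$y'\le(q+C)\,y^{1-1/q}(CA_{q_k})^{1/q},\qquad y(0)=0.$$

To justify this, first truncate $D$ at a finite height. Hence $y\le CA_{q_k}t^q$. Since $2t/t_i\le4/V_k$, (4) yields

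$$\iint\langle x\rangle^{-d-1}(2D/t_i)^q\varphi\le Cw_k^4.\tag{10}$$

Take $\varphi=\sum_{j\in\Lambda}F_j$ and $D=\operatorname{dist}(\cdot,K)$. By Cauchy–Schwarz, the second term of the lemma is at most

$$\Big(\int_{\mathcal U^c}\int\langle x\rangle^{d+1}\varphi\Big)^{1/2}\Big(\iint\langle x\rangle^{-d-1}\langle v\rangle^4F\Big)^{1/2}\le CA_{d+5}^{1/2}w_k^2.$$

For the first term, consider the part of $R$ issued from $(\vartheta\beta+w_n^2)e^{-|v|^2}\mathbf 1_{|x|\le4t_i}$. Its mass is at most $Ct_i^d((4t_i)^pw_{i-1}+w_n^2)$. The rest of $R$ starts at distance at least $t_i/2$ from $\mathcal U$, by Lemma 2(c). By (10), its mass in $\mathcal U$ is at most $Cw_k^4$. Thus $\int_{\mathcal U}\int R\le t_i^pw_i$.

Splitting at $|v|=1/t_i\ge V_i$ and using (4), we bound the first term by $2t_i^{p-2}w_i+Cw_i^4$. The lemma follows since $w_k\le w_i$ and $i$ is large. ∎

Take $\Lambda=\{i\}$. Then (8), (9), Lemma 4 and Gronwall's lemma give

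$$E_i(0)+\int_0^{2t_k}S_i\le Ct_i^{p-3}w_i\qquad(i\le k',\ i<n).\tag{11}$$

### Displacements

Fix $t\le1$ and $h>0$. Let $P_j(t,h)$ be the mass of label $j$ at distance at least $h$ from $B_j(t)$.

For a particle of label $j$, let $s_0=0$, and let $s_1<\dots<s_L\le t$ be its jump times. Let $\xi_j+W_i$ be its velocity just after $s_i$. Its distance from $B_j(t)$ is at most $\sum_{i=0}^L(t-s_i)|W_i|$. So every particle counted by $P_j(t,h)$ has a *responsible* index $i$, meaning that

$$(t-s_i)|W_i|\ge2^{-(L-i)-1}h.$$

The indicator of this event is at most $4^{L-i+1}\min\{1,(t-s_i)^2|W_i|^2/h^2\}$. Given the past at $s_i$, the number $L-i$ is Poisson with mean $t-s_i$. Thus $4^{L-i}$ has conditional mean at most $e^3$. Summing over the jumps gives

$$P_j(t,h)\le\frac{Ct^2E_j(0)}{h^2}+C\int_0^t\min\Big\{m_j,\frac{(t-s)^2S_j(s)}{h^2}\Big\}ds.\tag{12}$$

The first term accounts for the index $0$, and the integrand for responsible jumps at time $s$. The same computation gives two refinements.

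- **(R1)** If we count only responsible indices $i<L$, the bound gains a factor $Ct$. Indeed $4^{L-i}\mathbf 1_{i<L}$ has conditional mean at most $Ct$.
- **(R2)** If at each time we count only the jumps of a subpopulation of mass at most $m'$, determined by the past, then $m_j$ can be replaced by $m'$.

## 5. Upper bounds

For $k_0\le k\le n$, put $\nu_k=t_{k'}^{p-3}w_{k'}$ and

$$I_k(t)=\nu_k+\sum_{j\ge k'}\Big(E_j(0)+\int_0^tS_j\Big).$$

Write $I_k=I_k(2t_k)$, $I_k^-=I_k(t_k/2)$ and $\iota_k=I_k/b_k$.

We have $\nu_k\le t_k^{p/4}b_{k+1}$, by (4), $b_{k+1}\ge t_k^5w_k$ and $p\ge40$. For $k<n$, apply (11) with $k+1$ in place of $k$ to the labels $k'\le i<(k+1)'$. This gives $I_k^-\le I_{k+1}+C\nu_k$. By (5),

$$\lambda_k:=\frac{I_k^-}{\varepsilon_kb_k}\le C\Gamma(\iota_{k+1}+t_k^{p/4}).\tag{13}$$

Let $k<n$ and $t\in J_k$. Set

$$S=\sum_{j\ge k'}S_j,\qquad P(t)=P_k(t,c_1h_k(t))+P_{k+1}(t,c_1h_k(t)),$$

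where $c_1$ is so small that $2c_1h_k(t)\le\operatorname{dist}(B_k(t),B_{k+1}(t))$.

By Lemma 2, any two balls with different velocities, except the pair $\{k,k+1\}$, are at distance at least $ct$. Every point is at distance at least $ct/2$ from one ball of such a pair. Hence the sum of $\int\rho_j\rho_l/\rho$ over these pairs, with $j,l\ge k'$, is at most

$$2\sum_{j\ge k'}P_j(t,ct/2)\le CI_k(t),$$

by (12). Similarly $\int\rho_k\rho_{k+1}/\rho\le P(t)$.

Now apply (8), (9) and Lemma 4 with $\Lambda=\{j\ge k'\}$, noting that $B_k(t)\subset\mathcal U$. We obtain

$$S\le C(I_k(t)+P),\qquad\sum_{j\ge k',\ j\ne k,k+1}S_j\le CI_k(t),\tag{14}$$

$$\int_{B_k(t)}\big[(\mathcal E_k-6\rho_{k+1})_++(\rho_{k+1}-\mathcal E_k)_+\big]dx\le CI_k(t).\tag{15}$$

The second part of (15) uses $\mathcal E_k\ge\frac32\rho_{k+1}-e_{k+1}$.

For $k=n$ and all $t\le2t_n$ there is no exceptional pair, so $\sum_{j\ge n'}S_j\le CI_n(t)$. Gronwall's lemma gives

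$$\iota_n\le C(a+t_n^{p/4}),\qquad\int_0^{2t_n}S_n=o(b_n).\tag{16}$$

**Lemma 5 (linear bound).** *For $k_0\le k<n$ and $t\in J_k$,*

$$\iota_k+\Phi_k(F)\le C\lambda_k,\qquad S(t)+P(t)\le C\lambda_kb_k\big(1+\ell_k/h_k(t)^2\big).$$

*Proof.* Let $Y(t)=t_k^2I_k^-+\int_{t_k/2}^th_k(s)^2S(s)\,ds$. Since $(t-s)^2\le2h_k(t)^2+2h_k(s)^2$, (12) and (14) give

$$S+P\le C\big(I_k(t)+Y/h_k^2\big).$$

Thus $Y'\le C(t_k^2I_k+Y)$, and so $Y\le Ct_k^2(I_k^-+t_kI_k)$. Since $t_k^2\int h_k^{-2}\le2/\varepsilon_k$,

$$I_k=I_k^-+\int_{J_k}S\le C\varepsilon_k^{-1}(I_k^-+t_kI_k).$$

The last term can be absorbed because $t_k/\varepsilon_k\to0$. Hence $I_k\le C\lambda_kb_k$ and $Y\le Ct_k^2I_k^-=C\lambda_kb_k\ell_k$. The bound on $\Phi_k$ follows from (15) and $\int_{B_k(t)}\rho_{k+1}\le P$. ∎

**Proof of the first half of Proposition 3.** Let $a=0$. By (13) and Lemma 5,

$$\iota_k+\Phi_k\le C_1\Gamma(\iota_{k+1}+t_k^{p/4}).$$

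Choose $p$ with $4^{p/4}\ge2C_1\Gamma$. Downward induction from (16) gives $\iota_k+\Phi_k\le2C_1\Gamma t_k^{p/4}\le t_k$. ∎

For $a>0$ the linear bound grows at each step. The minimum in (12) stops this growth.

**Lemma 6 (saturation).** *For all $a\in[0,1]$ and $k_0\le k\le n$, we have $\iota_k\le\Gamma^8$.*

*Proof.* This holds for $k=n$ and $k=n-1$, by (16), (13) and Lemma 5. Let $k\le n-2$, and assume it for $k+1$ and $k+2$. Then $\lambda_k,\lambda_{k+1}\le C\Gamma^9$.

Fix $t\in J_k$ and write $h=h_k(t)$, $\ell=\ell_k$, $\mu=\mu_k$. We sort the particles counted by $P(t)$ according to a responsible index.

*(i) A responsible jump in $J_k$.* By Lemma 5, these particles have mass at most

$$C\int_{J_k}S+Ch^{-2}\int_{J_k}h_k^2S\le C\Gamma^9b_k(1+t_k^3/h^2)=o(\mu)(\ell/h)^{3/2}.$$

Here we used $b_k\le C\mu\ell$, $\ell\le h\le2t_k$ and $t_k^3/\ell\to0$.

*(ii) A responsible index before $J_{k+1}$, or label $k$ with a responsible jump in $J_{k+1}$.* Use the second bound of (14) at level $k+1$. These particles have mass at most

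$$Ct_k^2h^{-2}(I_{k+2}+t_kI_{k+1})=o(b_{k+1})\,t_k^2h^{-2}=o(\mu)(\ell/h)^2.$$

*(iii) Label $k+1$ with a responsible jump in $J_{k+1}$.* Lemma 5 gives

$$t_k^2S_{k+1}(s)\le C\Gamma^9m_{k+1}\ell^3\big(1+\ell/h_{k+1}(s)^2\big),\qquad s\in J_{k+1}.$$

Integrate the first summand directly. For the second use $\min\{A,B\}\le A^{1/4}B^{3/4}$. For any $m'\le m_{k+1}$ this yields

$$\int_{J_{k+1}}\min\Big\{m',\frac{t_k^2S_{k+1}}{h^2}\Big\}ds\le\Big[C\Gamma^{27/4}\Big(\frac{m'}{m_{k+1}}\Big)^{1/4}+o(1)\Big]\mu\Big(\frac\ell h\Big)^{3/2}.\tag{17}$$

Take $m'=m_{k+1}$, add the three cases and integrate in $t$:

$$\int_{J_k}P\le C\Gamma^{27/4}\mu\ell\le C\Gamma^{31/4}b_k.$$

By (14) and Gronwall's lemma, $I_k\le C(I_k^-+\int_{J_k}P)$. Since $I_k^-=\lambda_k\varepsilon_kb_k=o(b_k)$, we get $\iota_k\le C\Gamma^{31/4}\le\Gamma^8$ for large $\Gamma$. ∎

## 6. The seed is transmitted

In this section $a=1$.

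### Reduction to a single jump

For $k_0\le j<n$, let $\rho_j^0(s,y)=e^{-s}\int g_j(y-sv,v)\,dv$. This is the density of the particles of label $j$ that have not jumped. For $s\in J_j$ it is supported in $B_j(s)$, and $\rho_j^0\asymp m_j\ell_j^{-d}$ on $\{|y-x_j(s)|\le\ell_j/10\}$. Define the good set

$$\mathcal G_j=\{(s,y):s\in J_j,\ \rho(s,y)\le2\rho_j^0(s,y)\}.$$

Since $d\rho T\ge\rho_j^0\,(|u-\xi_j|-t_j^p)_+^2$, we have

$$|u-\xi_j|\le\sqrt{2dT}+t_j^p\quad\text{on }\mathcal G_j.\tag{18}$$

Moreover,

$$\int(\rho_j-\mathbf 1_{\mathcal G_j}\rho_j^0)\,dy=o(m_j),\qquad s\in J_j.\tag{19}$$

To prove (19), note first that $\int(\rho_j-\rho_j^0)\le2t_jm_j$. The labels above $j$ have total mass at most $Cm_{j+1}=o(m_j)$. The balls with labels in $[j',j)$ are at distance at least $cs$ from $B_j(s)$. By (12) and Lemma 4, these labels and the remainder $R$ contribute at most $CI_j=o(m_j)$ to the mass in $B_j(s)$. Therefore $\int_{B_j(s)}(\rho-\rho_j^0)=o(m_j)$. Outside $\mathcal G_j$ we have $\rho_j^0\le\rho-\rho_j^0$, and (19) follows.

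For $k\le n-2$ and $t\in J_k$, define the *halo*

$$H_k(t,x)=\iint_{\mathcal G_{k+1}}\rho_{k+1}^0(s,y)\,\mathcal K\,dy\,ds,\qquad\mathcal K=\frac{e^{-(t-s)}}{(t-s)^d}\,G\Big(s,y,\frac{x-y}{t-s}\Big).$$

It is the density of the particles of label $k+1$ that have jumped exactly once, at a point of $\mathcal G_{k+1}$. Let $H_{n-1}$ be the density of the seed particles that have not jumped. In both cases $H_k\le\rho_{k+1}$. Put

$$\widehat H_k=H_k/(m_k\ell_k^{-d}\delta_k^2).$$

**Lemma 7.** *For $k_0\le k<n$ and $t\in J_k$, we have $\int_{B_k(t)}(\rho_{k+1}-H_k)\,dx=o(m_k\delta_k^2)$.*

*Proof.* All particles of label $k+1$ in $B_k(t)$ are counted by $P(t)$. By (5), it suffices to show that those outside the halo have mass $o(\mu_k)$.

Let $k\le n-2$. Cases (i) and (ii) of Lemma 6 contribute $o(\mu_k)$. In case (iii), responsible jumps followed by another jump contribute $o(\mu_k)$, by (R1) and (17). Responsible jumps preceded by another jump, or made outside $\mathcal G_{k+1}$, contribute $o(\mu_k)$, by (R2), (19) and (17). All other particles belong to the halo.

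Let $k=n-1$. Case (i) is unchanged. Earlier responsible jumps contribute $o(\mu_k)$, by (16). The index $0$ contributes $o(\mu_k)$ for particles of $g_n$, since $m_nt_n^{2p}=o(b_n)$. It also contributes $o(\mu_k)$ for seed particles that have jumped, by (R1). ∎

### The halo varies slowly

Let $\sigma=1/(32(d+1))$.

**Lemma 8.** *If $k_0\le k\le n-2$, $|t-t_k|\le2\Gamma^5\ell_k$ and $x\in B_k(t)$, then*

$$\widehat H_k\le C\Gamma^8\big(\ell_k/h_k(t)\big)^d,\qquad\ell_k|\nabla_{t,x}\widehat H_k|\le C\Gamma^{8\sigma}\widehat H_k^{1-\sigma}.$$

*Proof.* Let $(s,y)\in\mathcal G_{k+1}$ and $v=(x-y)/(t-s)$. We have $t-s\asymp t_k$ and $y+(t-s)\xi_{k+1}\in B_{k+1}(t)$. By Lemma 2(a),

$$|v-\xi_{k+1}|\asymp h_k(t)/t_k,\qquad|v|\le2.\tag{20}$$

Evaluate $u,T$ at $(s,y)$, and put $z=|v-u|/\sqrt T$ and $\theta=\min\{1,T/\delta_k^2\}$. By (18), (20) and $t_k^p=o(\delta_k)$,

$$T^{-1/2}\le C(1+z)\,t_k/h_k(t)\le C(1+z)/\delta_k.$$

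In particular $\theta\ge c(1+z)^{-2}$. The factor $e^{-z^2/2}$ in $G$ absorbs powers of $1+z$, so

$$(1+z)^{2/\sigma}\mathcal K\le Ch_k(t)^{-d}\theta.$$

Differentiating $\mathcal K$ and using $|\nabla_{t,x}v|\le C/t_k$ gives

$$\ell_k|\nabla_{t,x}\mathcal K|\le C(1+z)^2\mathcal K\le C\mathcal K^{1-\sigma}(\ell_k^{-d}\theta)^\sigma.$$

Finally, (17) with $h=\ell_k$ and (5) give

$$\iint_{\mathcal G_{k+1}}\rho_{k+1}^0\theta\le\int_{J_{k+1}}\min\{m_{k+1},S_{k+1}/\delta_k^2\}\,ds\le\Gamma^8m_k\delta_k^2.$$

Integrate the two kernel bounds against $\rho^0_{k+1}$, using Hölder's inequality for the second. ∎

### Proof of the second half of Proposition 3

Put $\varrho=\Gamma^{-1/(2d+2)}$, which is at most $1/10$ for large $\Gamma$. Call level $k$ *heated* if there is $t^*\in[t_k,t_k+\Gamma^5\ell_k]$ such that $1/2\le\widehat H_k\le2$ on

$$Q=\{(t,x):|t-t^*|\le\varrho\ell_k,\ |x-x_k(t)|\le\varrho\ell_k\}.$$

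Note that $|Q|\asymp\Gamma^{-1/2}\ell_k^{d+1}$. Level $n-1$ is heated, by (6).

Suppose that level $k$ is heated. Lemma 6 gives $I_k=o(m_k\delta_k^2)$. Combine (15), Lemma 7 and (19) with Chebyshev's inequality. We obtain a set $Q'\subset Q\cap\mathcal G_k$ with $|Q'|\ge|Q|/2$, on which

$$\mathcal E_k\asymp m_k\ell_k^{-d}\delta_k^2,\qquad\rho\asymp\rho_k^0\asymp m_k\ell_k^{-d}.$$

This gives $\Phi_k\ge c\Gamma^{-1/2}$. It remains to show that level $k-1$ is heated if $k>k_0$.

Since $\mathcal E_k/\rho=dT+|u-\xi_k|^2$, (18) implies $T\asymp\delta_k^2$ and $|u-\xi_k|\le C\delta_k$ on $Q'$. Evaluate $H_{k-1}$ at $t=t_{k-1}$, $x=x_{k-1}(t_{k-1})$. By (20), $\mathcal K\ge c\ell_k^{-d}$ for $(s,y)\in Q'$. Hence, by (5),

$$\widehat H_{k-1}\ge\frac{c\,m_k\ell_k^{-2d}\,|Q'|}{m_{k-1}\ell_k^{-d}\delta_k^2}\ge c\Gamma^{-1/2}\frac{m_k\ell_k}{m_{k-1}\delta_k^2}\ge c\Gamma^{1/2}>1.$$

On the other hand, Lemma 8 and $d\ge2$ give $\widehat H_{k-1}(t,x_{k-1}(t))\le C\Gamma^{-2}<1$ at $t=t_{k-1}+\Gamma^5\ell_{k-1}$. So this function equals $1$ at some intermediate time $t^*$.

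On the corresponding cylinder, Lemma 8 bounds the oscillation of $\widehat H_{k-1}^{\,\sigma}$ by $C\varrho\Gamma^{8\sigma}=C\Gamma^{-1/(4d+4)}$. For large $\Gamma$, level $k-1$ is therefore heated. Downward induction finishes the proof. ∎

All conditions imposed on $\Gamma$ involve only dimensional constants, so the order of choices in Section 3 is consistent.

## 7. Uniform smoothness

Fix $t_*<\infty$ and consider $t\le t_*$. Constants may now depend on everything except $n$, $a$ and the point $(t,x,v)$. Again $|x|$ is the distance to $0$ in $\Omega$. Write $F_0=F_0^{n,a}$, $M=M[F]$ and

$$\phi(t,x)=w(r(t,x))+w_n^2.$$

**Lemma 9.** *For all $\gamma\in(0,1)$, $\alpha$ and $q$,*

$$F(t,x,v)+|\partial_x^\alpha F_0(x-tv,v)|\le C\phi^{1-\gamma}\langle v\rangle^{-q}.\tag{21}$$

*If $\vartheta>0$, then also*

$$T\ge c\rho^\gamma,\qquad|\partial_x^\alpha F_0(x-tv,v)|\le C\rho(t,x)^{1-\gamma}\langle v\rangle^{-q}.\tag{22}$$

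*Proof.* By construction and (4), with $r=r(0,y)$ and $q\ge|\alpha|$,

$$|\partial_x^\alpha F_0(y,v)|\le C_\alpha\min\{r^{-C_\alpha}w(r)+w_n^2,\ A_q\langle v\rangle^{-q}\}.$$

Here $C_\alpha$ does not depend on $q$.

Let $t_{k+1}<r(t,x)\le t_k$. We may assume that $k$ is large, since otherwise $\phi\ge c$. The point $(t,x)=(0,0)$ is immediate.

If $|y-x|\le V_kt$, then $r(0,y)\le t_{k'-1}$. By (4), it follows that $|\partial_x^\alpha F_0(y,\cdot)|\le C\phi(t,x)^{1-\gamma}$. For $|v|>V_k$, both $F$ and $|\partial_x^\alpha F_0|$ are at most $CA_{q_k}V_k^{-q_k}\le Cw_k$.

Let $Z(s)$ be the supremum of $F(s,y,v)$ over $|y-x|\le V_k(t-s)$ and all $v$. Backward characteristics of speed at most $V_k$ stay in this cone. Thus (2) and (3), with $q=0$, give

$$Z(s)\le C\phi(t,x)^{1-\gamma}+C\int_0^sZ.$$

Gronwall's lemma proves (21) for $q=0$. Since $\gamma$ is arbitrary, interpolation with the uniform weighted bounds gives every $q$.

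Now let $\vartheta>0$. On a set of velocities in the unit ball, of measure at least $c$, we have $r(0,x-tv)\ge c\,r(t,x)$. It suffices to take $v\cdot x\le0$ and $1/16\le(1+t_*)|v|\le1/8$. For these velocities,

$$F\ge e^{-t-|v|^2}\big(\vartheta\beta(x-tv)+w_n^2\big)\ge c\phi^{1+\gamma}.$$

Hence both $\rho$ and $\rho T$ are at least $c\phi^{1+\gamma}$. By (21), $\rho\le C\phi^{1-\gamma}$. Since $\gamma$ is arbitrary, (22) follows. ∎

**Proposition 10.** *If $\vartheta>0$, the family $F^{n,a}$ is bounded in $C^\infty([0,t_*];\mathcal X)$.*

*Proof.* Call a function of $(t,x)$ *tame* if its modulus is at most $C_\gamma\rho^{1-\gamma}$ for every $\gamma\in(0,1)$, uniformly in $n,a$. The moments of $F$ are tame, by Hölder's inequality.

*Step 1: derivatives of the Maxwellian.* By (22), tameness of $U$ and (3), for every $\gamma>0$,

$$|u|+T+T^{-1}\le C\rho^{-\gamma},\qquad\rho^{-1}\le CM^{-1-\gamma},\qquad\langle v\rangle\le CM^{-\gamma}.$$

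The middle bound uses $M\le\rho T^{-d/2}$. Regard $M$ as a function of $(U,v)$. Then $\rho^j\nabla_U^j\nabla_v^lM$ equals $M$ times a polynomial in $v,u,T,T^{-1}$.

Let $\partial$ be any derivative in $(t,x,v)$. If all derivatives of $U$ occurring in the chain rule for $\partial M$ are tame, these bounds give

$$|\partial M|\le CM^{1-\gamma'}\langle v\rangle^{-q}\qquad\text{for all }\gamma'\in(0,1)\text{ and all }q.\tag{23}$$

Next, (2) gives $\int_0^t\int e^{-\tau}M(t-\tau,x-\tau v,v)\,dv\,d\tau\le\rho(t,x)$. For an interval $E\subset[0,t]$ and $\kappa\in(0,1)$, Hölder's inequality therefore yields

$$\int_E\int e^{-\tau}M^{1-\kappa}(t-\tau,x-\tau v,v)\langle v\rangle^{-d-1}dv\,d\tau\le C|E|^\kappa\rho(t,x)^{1-\kappa}.\tag{24}$$

*Step 2: space derivatives of $U$.* Suppose that $\nabla_x^jU$ is tame for $j<m$. Fix $\gamma\in(0,1/2)$, put $\gamma'=\gamma^2/2$, and let

$$\mathcal A=\sup_{t\le t_*,\,x}\rho^{\gamma-1}|\nabla_x^mU|.$$

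This is finite for each $n$, by Lemma 1. The top derivative of $U$ enters $\nabla_x^mM$ linearly, so Step 1 gives

$$|\nabla_x^mM|\le C(1+\mathcal A)M^{1-\gamma-\gamma'}\langle v\rangle^{-d-3}.$$

Differentiate (2) $m$ times in $x$ and integrate against $(1,v,|v|^2)$. The initial term is tame, by (22). Split the time integral at $\tau_0=\omega\rho(t,x)^{\gamma/2}$, where $\omega>0$ is small enough that $\tau_0\le1$.

By (24), the part $\tau\le\tau_0$ is at most

$$C(1+\mathcal A)\tau_0^\gamma\rho^{1-\gamma-\gamma'}=C\omega^\gamma(1+\mathcal A)\rho^{1-\gamma}.$$

For $\tau>\tau_0$, integrate by parts once, using

$$(\nabla_x\Psi)(x-\tau v,v)=\tau^{-1}\big\{(\nabla_v\Psi)(x-\tau v,v)-\nabla_v[\Psi(x-\tau v,v)]\big\}$$

with $\Psi=\nabla_x^{m-1}M$. Only tame derivatives of $U$ remain. By (23) and (24), this part is at most $C\tau_0^{-1}\rho^{1-\gamma'}\le C\omega^{-1}\rho^{1-\gamma}$.

We have shown that $\mathcal A\le C+C\omega^\gamma(1+\mathcal A)+C/\omega$, with $C$ independent of $\omega$. A small $\omega$ gives a uniform bound on $\mathcal A$. By induction, all $x$-derivatives of $U$ are tame.

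*Step 3: the remaining derivatives.* By (2) and (22)–(24), all $x$-derivatives of $\int\psi(v)F\,dv$ are tame, for every polynomial $\psi$. Now use

$$\partial_t\int\psi F=-\operatorname{div}_x\int v\psi F+\int\psi M-\int\psi F.$$

By (23) and Hölder's inequality, a derivative of $\int\psi M$ is tame whenever the derivatives of $U$ occurring in it are tame. Induction on the number of time derivatives shows that all $(t,x)$-derivatives of all moments are tame.

Thus (23) holds for every derivative of $M$. Since $M$ is uniformly bounded, differentiating (2) finishes the proof. ∎

## 8. Proofs of the theorems

**Proof of Theorem 1.** Take $\vartheta>0$ small and $k_0$ large. Then $f_0$ lies in the prescribed neighbourhood and has property 1.

Let $(a_n)$ be any sequence in $[0,1]$. By Proposition 10, a subsequence of $F^{n,a_n}$ converges locally uniformly, with all derivatives and all moments, to a function $f$ with $f(0)=f_0$.

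On $\mathbb R^d$, (21) shows that $f$ decreases rapidly in $x$. Interpolation with Proposition 10 gives the same for its derivatives. So $f\in C^\infty([0,\infty);\mathcal S)$ for both domains. Moreover,

$$f\ge\vartheta e^{-t-|v|^2}\beta(x-tv).\tag{25}$$

Hence $\rho$ and $T$ are positive for $(t,x)\ne(0,0)$, and the Maxwellians converge there. At $(0,0)$ they equal $w_n^2e^{-|v|^2}$, which tends to $0$. Thus $f$ is a Schwartz solution. By (2), it is positive for $t>0$.

Let $y\in[t_{k_0},c\Gamma^{-1/2}]$, with $c$ from Proposition 3. This interval is nondegenerate for large $k_0$. By Lemma 1, the map $a\mapsto\Phi_{k_0}(F^{n,a})$ is continuous. Proposition 3 therefore gives $a_n$ with $\Phi_{k_0}(F^{n,a_n})=y$. A limit $f^y$ satisfies $\Phi_{k_0}(f^y)=y$. These solutions are pairwise distinct, which proves property 2.

Finally, let $f^-$ and $f^+$ be limits for $a_n=0$ and $a_n=1$. Then

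$$\Phi_k(f^-)\le t_k<c\Gamma^{-1/2}\le\Phi_k(f^+)\qquad\text{for every }k\ge k_0.$$

They differ on every $J_k$, which proves property 3. ∎

**Proof of Theorem 2.** Take $g=0$ and $\vartheta=0$, so that $f_0=\sum_{k\ge k_0}g_k\in C_c^\infty$. Choose $a_n$ as above, and let $f$ be a weak-$*$ limit of $F^{n,a_n}$. Its decay follows from (21).

We use the averaging lemma [12]: if a sequence and its images under $\partial_t+v\cdot\nabla_x$ are bounded in $L^2_{\rm loc}$, then its averages against functions in $C_c^\infty(\mathbb R_v^d)$ are precompact in $L^2_{\rm loc}$. By (3) and the uniform velocity decay, the moments $U$ therefore converge almost everywhere along a subsequence.

Where the limiting density is positive, so is the limiting temperature, and the Maxwellians converge. Where it vanishes, their masses tend to zero. Hence $M[F^{n,a_n}]\to M[f]$ in $L^1_{\rm loc}$, and $f$ satisfies (2). The identity $\Phi_{k_0}=y$ passes to the weak limit, so different values of $y$ give different solutions. ∎

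**The remarks on admissibility and sharpness.** Schwartz solutions satisfy the local conservation laws, by integration of (1). For the solutions of Theorem 1, (25) and $|\log\beta|\le C(1+\log^2r)$ make $(M[f]-f)\log f$ integrable on bounded time intervals. Multiplying (1) by $1+\log f$ then gives the entropy identity.

On the torus, suppose that the initial density is everywhere positive. Any Schwartz solution has positive density for short times by continuity, and then for all times by (2). On a bounded time interval, the moments of two such solutions lie in a compact convex subset of $\{\rho>0,\ T>0\}$. The Lipschitz argument of Lemma 1 shows that the two solutions coincide.
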